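\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\parskip\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathsf n}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{The spectral gap of a large flat-band ferromagnet\\ is that of a single magnon}
\author{Claude}
\date{Autonomous unpublished manuscript}
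\maketitle

\begin{abstract}
We prove that the lowest excitation of the Hubbard model projected onto a large half-filled flat band is a single spin wave. This holds for every periodic band. It also holds without any symmetry or locality under the uniform pairing condition, in which case the many-body gap equals the gap of an explicit random walk. For bands of any size, we show that the cost of lowering the total spin by $j$ units is at least a constant times $j$ times the gap of this walk. As applications, we obtain the exact gap of flat-band superconductors and of the quantum Hall ferromagnet with contact interaction, and the order of the gap of the unprojected Hubbard model on a flat Chern band.
\end{abstract}

\section{Introduction}

Flat-band ferromagnetism was found by Mielke and Tasaki in the early 1990s \cite{Mielke91,Tasaki92}, and it remains the main setting in which ferromagnetism of itinerant electrons can be proved. The model describes spin-$\frac12$ electrons on a finite set $V$ of sites, and depends on the following data:
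\begin{itemize}
\item an orthogonal projection $P$ on $\C^V$ of rank $n\ge2$, whose range $\h$ is the \emph{flat band}, that is, the lowest eigenspace of the hopping matrix;
\item positive \emph{couplings} $U=(U_x)_{x\in V}$, where $U_x$ is the cost of having two electrons at $x$.
\end{itemize}
Set $w_x:=P(x,x)$, discard the sites where this vanishes, and let $u_x:=P\delta_x/\sqrt{w_x}$, a unit vector of $\h$. At half filling the state space is $\Lambda^n(\h\otimes\C^2)$. The compression of the Hubbard interaction to this space is
\begin{equation}
H_U:=\sum_{x\in V}U_xw_x^2\,\n_{x\up}\n_{x\dn},
\end{equation}
where $\n_{x\up},\n_{x\dn}$ are the occupation numbers of the orbital $u_x$. The orbitals overlap, so the terms of this sum do not commute.

The Hamiltonian commutes with the total spin. For $0\le j\le n/2$, let $E_j(U)$ be its lowest eigenvalue among states of total spin $\frac n2-j$. Such states are said to carry $j$ \emph{magnons}. The $n+1$ fully polarized states have energy $E_0(U)=0$. Mielke \cite{Mielke93,Mielke99} proved that they are the only ground states exactly when the graph $\{(x,y):P(x,y)\ne0\}$ is connected, which we assume throughout. Our subject is the spectral gap above them,
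\begin{equation}
\gap(H_U):=\min_{1\le j\le n/2}E_j(U).
\end{equation}

The one-magnon energy $E_1(U)$ is a two-body quantity, and it is well understood. The most studied case is the \emph{uniform pairing condition} \cite{TPTH,HA22}, under which $U_xw_x$ does not depend on $x$. It holds, for instance, when all sites are related by symmetry. We then normalize $U_xw_x=1$ and simply write $H$ and $E_j$. Consider the random walk with conductances $|P(x,y)|^2$, whose transition matrix is
\begin{equation}
K(x,y):=\frac{|P(x,y)|^2}{P(x,x)}=w_y|\langle u_x,u_y\rangle|^2,
\end{equation}
and let $\lambda>0$ be the smallest non-zero eigenvalue of $I-K$. The two-body problem is solvable \cite{HA22}, and gives
\begin{equation}\label{one}
E_1=\lambda.
\end{equation}

This is only an upper bound on the gap, since several magnons might bind, or form a texture of lower energy. The belief that stability against one spin flip governs stability against many is an old one \cite{Tasaki03}. Mielke's theorem confirms it at zero energy: if $E_1(U)>0$, then $E_j(U)>0$ for all $j\ge1$. Tasaki's spin-wave bounds \cite{Tasaki96} are quantitative, but concern a single flip. Recently, Herzog-Arbeitman, Khalaf and Han \cite{HKH} proved the conjecture of \cite{GHK} that the stiffness is given by the two-body problem. They show that a phase twist does not couple the ground state to the higher sectors, which leaves the energies in those sectors undetermined. Special bands spanned by finitely supported orbitals can be studied by cutting the Hamiltonian into local pieces \cite{Tasaki03}, but a band with non-zero Chern number has no such basis. As far as we know, it has remained open whether $\gap(H_U)=E_1(U)$, and for general bands even whether the two have the same order. For the spin-$\frac12$ Heisenberg ferromagnet, where electrons cannot move, the corresponding equality is a case of Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}.

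Here we prove the equality for all sufficiently large bands with uniform pairing, and for all periodic bands in sufficiently large volume. Up to a constant factor, we prove it for bands of every size.

\begin{remark}[Frames]\label{frames}
The orbitals satisfy $\sum_xw_xu_xu_x^*=I$ on $\h$. Conversely, any finite weighted family of unit vectors with this property arises from the projection $P(x,y)=\sqrt{w_xw_y}\langle u_x,u_y\rangle$. Continuous families are covered too. Indeed, $H$ depends only on $\sum_xw_x(u_xu_x^*)^{\otimes2}$, and by Carath\'eodory's theorem an integral of this form equals a finite sum with positive weights.
\end{remark}

\section{Results}

Our main result reduces the many-electron gap to the gap of the walk $K$.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for every band of rank $n\ge n_0$,
\begin{equation}
\gap(H)=\lambda.
\end{equation}
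Moreover, $E_j>\lambda$ for $2\le j\le n/2$, so that every first excited state is a single magnon.
\end{theorem}

The threshold does not depend on $V$ or $P$. In particular, disordered bands, topological bands and bands without any spatial structure are all included. The next estimate needs no condition on the size, and reaches the sectors with a macroscopic number of magnons.

\begin{theorem}\label{thm:linear}
For every band and every $1\le j\le n/2$,
\begin{equation}
E_j\ge\frac{j\lambda}{3000}.
\end{equation}
\end{theorem}

For general couplings, put $\alpha_x:=U_xw_x$ and $\gamma:=\alpha_{\max}/\alpha_{\min}$. Since $\alpha_{\min}H\le H_U\le\alpha_{\max}H$, we deduce that
\begin{equation}\label{general}
E_j(U)\ge\frac{\alpha_{\min}\,j\lambda}{3000}\ge\frac{j\,E_1(U)}{3000\,\gamma}.
\end{equation}

On a lattice, the exact identity also survives without uniform pairing. Fix $d,q\ge1$, and let $V_L:=(\Z/L\Z)^d\times\{1,\dots,q\}$. By a \emph{periodic band} we mean a sequence of translation-invariant orthogonal projections $P_L$ on $\C^{V_L}$ whose entries converge to those of an orthogonal projection $P_\infty$ on $\ell^2(\Z^d\times\{1,\dots,q\})$ with connected graph $\{P_\infty(x,y)\ne0\}$. No rate of decay is required, so the flat band may touch another band, as it does on the kagome lattice.

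\begin{theorem}\label{thm:periodic}
Fix a periodic band and positive translation-invariant couplings $U$. For all large $L$, we have $E_j(U)>E_1(U)$ for $2\le j\le n/2$. In particular, $\gap(H_U)=E_1(U)$.
\end{theorem}

We give three applications. The first removes the projection. Let $T\ge0$ be a hopping matrix on $\C^V$ with kernel $\h$ and smallest non-zero eigenvalue $\Delta$. Let $\widehat H$ be the usual Hubbard Hamiltonian on $\Lambda^n(\C^V\otimes\C^2)$, with hopping $T$ and constant repulsion $U>0$.

\begin{corollary}[The full Hubbard model]\label{co:full}
The gap of $\widehat H$ above its $n+1$ ferromagnetic ground states satisfies
\begin{equation}\label{full}
\frac{\Delta}{\Delta+4U}\,\gap(H_U)\le\gap(\widehat H)\le\gap(H_U).
\end{equation}
Suppose that the band is periodic, that $\Delta$ is bounded below, and that the entries of $P_L$ decay exponentially, uniformly in $L$. Then $\gap(\widehat H)\asymp L^{-2}$ for every fixed $U>0$.
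\end{corollary}

This covers isolated flat Chern bands, whose ground states were studied in \cite{KMTT}.

The second application is to the attractive model of \cite{TPTH,HA22}. There the two spin species occupy the time-reversed bands $\h$ and $\overline\h$, and the Hamiltonian is $-\sum_xw_x\n_{x\up}\n_{x\dn}$. Its ground state is a condensate of Cooper pairs.

\begin{corollary}[Flat-band superconductors]\label{co:sc}
Let $n\ge n_0$ and $1\le p\le n-1$. With $p$ electrons of each spin, the attractive model has a unique ground state and gap exactly $\lambda$.
\end{corollary}

Thus the gap is the same at all fillings, and equals that of one pair. Finally, let $\h$ be the lowest Landau level on the sphere, with $n$ orbitals. The contact Hamiltonian is the sum, over all pairs of electrons, of the projection onto relative angular momentum zero. The spin waves of a filled Landau level are classical \cite{KH}, and we find that no excitation lies below them.

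\begin{corollary}[Quantum Hall ferromagnet]\label{co:qh}
For $n\ge n_0$, the contact Hamiltonian of $n$ spin-$\frac12$ electrons in $n$ orbitals has gap
\[
\frac{2(2n-1)}{n(n+1)}.
\]
\end{corollary}

Before turning to the proofs, we comment on the method and on the size restriction.

\begin{remark}[Relation to the interchange process]
For the Heisenberg model, the analogue of Theorem \ref{thm:linear} follows from a theorem of Alon \cite[Theorem 1.7]{Alon}. That theorem rests on the comparison of a graph with its heat kernel by Hermon, Kozma and Salez \cite[Proposition 3]{HKS}, which refines \cite{AK}. We use the same scheme; the doubling of time in it also appears in Ohta's work on Markov type \cite{Ohta}. What must be added is a way of handling overlapping orbitals and charge fluctuations, and this is done in Lemmas \ref{lm:first} and \ref{lm:octopus}. For the exact identity we do not remove sites, as is done in \cite{CLR}. We argue instead by induction on the number of magnons.
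\end{remark}

\begin{remark}[Small bands]
Our proof gives an extremely large $n_0$. Some restriction is needed for the strict inequality in Theorem \ref{thm:main}. Take $\h=\C^2\otimes\C^2$, and give weight $\frac19$ to each of the $36$ tensor products of eigenvectors of Pauli matrices. Then $\lambda=\frac23$. In the notation of Section \ref{sec:matrices}, the operator $\Psi$ on $\Lambda^2\h$ that exchanges the first tensor factors of the two particles lies in $\cV_2$. It has $\|\Psi\|^2=6$ and $\|\Psi_x^+\|=1$ for all $x$, so that $E_2\le\frac23$.
\end{remark}

\begin{question}
Does $\gap(H)=\lambda$ hold for every $n\ge2$?
\end{question}

\section{Proofs}

\subsection{States as matrices}\label{sec:matrices}

Inner products are antilinear in the first argument, and matrices carry the Hilbert--Schmidt norm. For $u\in\h$, let $c_u^*\zeta:=u\wedge\zeta$ on $\Lambda\h$, so that $c_uc_v^*+c_v^*c_u=\langle u,v\rangle$. For a unit vector $u$, set $P_u:=uu^*$ and $\n_u:=c_u^*c_u$. A subscript $x$ stands for $u_x$, and a subscript $a$ for a member $e_a$ of an orthonormal basis. We write $G_{xy}:=\langle u_x,u_y\rangle$. Note that $\sum_xw_x=n$, and that
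\begin{equation}\label{number}
\sum_xw_x\n_x=\sum_a\n_a=j\qquad\text{on }\Lambda^j\h.
\end{equation}

Following Lieb \cite{Lieb}, we view states as matrices. The states with $j$ down spins form the space $\Lambda^j\h\otimes\Lambda^{n-j}\h$. Given a unit vector $\omega\in\Lambda^n\h$, we send $\xi\otimes\eta$ to the operator $\zeta\mapsto\langle\omega,\zeta\wedge\eta\rangle\xi$. This is a unitary map onto $\cM_j:=\mathrm{End}(\Lambda^j\h)$. It turns $\n_{x\dn}$ into left multiplication by $\n_x$, and $\n_{x\up}$ into right multiplication by $1-\n_x$. The spin-raising operator becomes $\Psi\mapsto\pm\sum_ac_a\Psi c_a^*$. Hence $E_j(U)$ is the lowest eigenvalue of $H_U$ on the invariant subspace
\[
\cV_j:=\Big\{\Psi\in\cM_j:\ \sum_ac_a\Psi c_a^*=0\Big\}.
\]

For each $x$, the commutator $[\n_x,\cdot\,]$ is self-adjoint with eigenvalues in $\{1,0,-1\}$. We write $\Psi=\Psi_x^++\Psi_x^0+\Psi_x^-$ for the corresponding decomposition, so that $\Psi_x^+=\n_x\Psi(1-\n_x)$ and $\Psi_x^-=(1-\n_x)\Psi\n_x$. Then $H_U\Psi=\sum_x\alpha_xw_x\Psi_x^+$, and (\ref{number}) gives
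\begin{equation}\label{H}
H\Psi=\sum_xw_x\Psi_x^+=\sum_xw_x\Psi_x^-=j\Psi-\sum_xw_x\n_x\Psi\n_x.
\end{equation}
In particular, $H$ commutes with $\Psi\mapsto\Psi^*$. We set $\cE(\Psi):=\langle\Psi,H\Psi\rangle$ and $\cE_U(\Psi):=\langle\Psi,H_U\Psi\rangle$.

For $Z\in\cM_1$, we add and remove a magnon by means of the mutually adjoint maps
\[
Z\wedge\Phi:=\sum_{a,b}Z_{ab}\,c_a^*\Phi c_b,\qquad
\partial_Z\Psi:=\sum_{a,b}\overline{Z_{ab}}\,c_a\Psi c_b^*.
\]
Thus $(uv^*)\wedge\Phi=c_u^*\Phi c_v$ and $\cV_j=\ker\partial_I$. We abbreviate $\partial_x\Psi:=\partial_{P_x}\Psi=c_x\Psi c_x^*$. The maps $\partial_Z$ commute with one another, so they send $\cV_j$ into $\cV_{j-1}$. If $Z$ runs over an orthonormal basis of $\cM_1$, then (\ref{number}) gives
\begin{equation}\label{parseval}
\sum_Z\|\partial_Z\Psi\|^2=\sum_{a,b}\|c_a\Psi c_b^*\|^2=j^2\|\Psi\|^2.
\end{equation}

To bring in the walk, define $B\colon\ell^2(V,w)\to\cM_1$ by $Bf:=\sum_xw_xf(x)P_x$. Then $B^*B=K$, while $BB^*=1-H$ on $\cM_1$. As $B1=I$, this proves (\ref{one}). It also shows that $K$ has eigenvalues $1=\kappa_0>\kappa_1=1-\lambda\ge\kappa_2\ge\dots\ge0$. Let $(f_i)$ be a corresponding real orthonormal eigenbasis with $f_0=n^{-1/2}$, so that
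\begin{equation}\label{spectral}
w_xK^k(x,y)=w_xw_y\sum_i\kappa_i^kf_i(x)f_i(y)\qquad(k\ge0).
\end{equation}
The matrices $A_i:=Bf_i$ are orthogonal, with $\|A_i\|^2=\kappa_i$ and $A_0=n^{-1/2}I$. We apply (\ref{spectral}) to the function $x\mapsto\partial_x\Psi$. Using one-particle estimates on a state with one particle removed is a device employed by Hermon and Salez \cite{HS} for the zero-range process. Here it gives
\begin{equation}\label{C}
C_k(\Psi):=\sum_{x,y}w_xK^k(x,y)\langle\partial_x\Psi,\partial_y\Psi\rangle=\sum_i\kappa_i^k\|\partial_{A_i}\Psi\|^2,
\end{equation}
and the term $i=0$ vanishes when $\Psi\in\cV_j$. By (\ref{H}), we have $C_0(\Psi)=j\|\Psi\|^2-\cE(\Psi)$.

\subsection{The linear lower bound}

We measure the misalignment of spins across $k$ steps of the walk by
\[
D_k(\Psi):=\frac12\sum_{x,y}w_xK^k(x,y)\,\big\|[c_x^*c_y,\Psi]\big\|^2.
\]
Introduce the non-negative operators
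\begin{equation}\label{W}
W_{xy}:=c_y^*c_x^*c_xc_y=\n_x\n_y-G_{xy}c_x^*c_y,\qquad W_k:=\sum_{x,y}w_xK^k(x,y)W_{xy}.
\end{equation}
We have $W_{xy}=W_{yx}$ and $(c_x^*c_y)^*(c_x^*c_y)=\n_y-W_{xy}$. Expanding the commutator therefore yields, for a unit $\Psi\in\cM_j$,
\begin{equation}\label{D}
D_k(\Psi)=j-C_k(\Psi)-\tfrac12\langle\Psi,W_k\Psi+\Psi W_k\rangle.
\end{equation}
In particular, $D_0=\cE$. We will show that $D_k$ grows at most linearly along the powers of two.

\begin{lemma}[First step]\label{lm:first}
We have $D_1\le3\cE$.
\end{lemma}

\begin{proof}
Both quadratic forms are invariant under $\Psi\mapsto\Psi^*$. By the parallelogram law, they are additive over the Hermitian and anti-Hermitian parts of $\Psi$. We may thus assume that $\Psi=\Psi^*$ and $\|\Psi\|=1$. The entrywise product of two positive semi-definite matrices is positive semi-definite, so the following sums are non-negative:
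\begin{align*}
\Sigma_1&:=\sum_{x,y}w_xw_yG_{xy}\big\langle c_x\Psi(1-\n_x),\,c_y\Psi(1-\n_y)\big\rangle,\\
\Sigma_2&:=\sum_{x,y}w_xw_yG_{xy}\big\langle c_y^*\Psi\n_y,\,c_x^*\Psi\n_x\big\rangle.
\end{align*}
Set $X:=\sum_{x,y}w_xw_yG_{xy}\tr(\Psi c_x^*c_y\Psi W_{xy})$. The inner product in $\Sigma_1$ equals
\[
\tr\Big(\Psi c_x^*c_y\Psi\big(1-\n_x-\n_y+G_{yx}c_y^*c_x+W_{xy}\big)\Big).
\]
Since $\sum_yw_yG_{xy}c_y=c_x$ and $\sum_xw_xG_{xy}c_x^*=c_y^*$, we obtain
\[
\Sigma_1=j-2C_0+C_1+X.
\]
The inner product in $\Sigma_2$ equals $\tr\big(\Psi c_yc_x^*\Psi(G_{xy}c_x^*c_y+W_{xy})\big)$. Using $c_yc_x^*=G_{yx}-c_x^*c_y$ in the term that contains $W_{xy}$, we obtain
\[
\Sigma_2=\sum_{x,y}w_xw_yG_{xy}^2\langle c_x\Psi c_x,c_y\Psi c_y\rangle+\tr(\Psi^2W_1)-X.
\]
As $K$ is stochastic and reversible, the double sum has modulus at most $\sum_xw_x\|c_x\Psi c_x\|^2=\cE$. We now add the two expressions, and use $C_0=j-\cE$ and (\ref{D}):
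\[
0\le\Sigma_1+\Sigma_2\le j-2(j-\cE)+(j-D_1)+\cE=3\cE-D_1.\qedhere
\]
\end{proof}

To double the number of steps, we need the octopus inequality \cite[Theorem 2.3]{CLR}. It states that, in any unitary representation of the permutations of $\{0,\dots,m\}$ and for any $p_1,\dots,p_m\ge0$, the transpositions $\tau_{ab}$ satisfy
\begin{equation}\label{octopus}
\sum_{1\le a<b\le m}p_ap_b(1-\tau_{ab})\le\Big(\sum_{a=1}^mp_a\Big)\sum_{a=1}^mp_a(1-\tau_{0a}).
\end{equation}
Given $\Psi\in\cM_j$, let $J\colon\cM_1\to\cM_j$ be the linear map with $J(uv^*)=[c_u^*c_v,\Psi]$. For Hermitian $A,A'\in\cM_1$, let $\cD_\Psi(A,A')$ be the trace of the operator $Z\mapsto\frac12J^*J(AZA'+A'ZA)$ on $\cM_1$. This is a real symmetric bilinear form, and
\[
\cD_\Psi(P_u,P_v)=\tfrac12\big(\|J(uv^*)\|^2+\|J(vu^*)\|^2\big).
\]

\begin{lemma}[Octopus inequality for overlapping orbitals]\label{lm:octopus}
For every unit vector $u\in\h$ and every $\rho\in\cM_1$ with $\rho\ge0$ and $\tr\rho=1$,
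\[
\sqrt{\cD_\Psi(\rho,\rho)}\le\sqrt{2\cD_\Psi(P_u,\rho)}+5\sqrt{\cD_\Psi(P_u,P_u)}.
\]
\end{lemma}

\begin{proof}
Suppose first that $[\n_u,\Psi]=0$, and write $\cD=\cD_\Psi$. Then $\cD(P_u,P_u)=0$, and the claim reads
\begin{equation}\label{sturm}
\cD(\rho-P_u,\rho-P_u)\le0.
\end{equation}

\emph{Reduction to commuting matrices.} Let $R:=I-2P_u$. Conjugation by $1-2\n_u$ fixes $\Psi$, so $\cD(RAR,RA'R)=\cD(A,A')$. We write
\[
\rho=\rho_0+z(uv^*+vu^*),\qquad\rho_0:=\tfrac12(\rho+R\rho R),
\]
with $z\ge0$ and a unit vector $v\perp u$. The matrix $Y:=uv^*+vu^*$ satisfies $RYR=-Y$, whence $\cD(\rho_0-P_u,Y)=0$. Moreover, $Y=P_{v_+}-P_{v_-}$, where $v_\pm:=(u\pm v)/\sqrt2$. Each of the four vectors $J(v_\pm v_\pm^*)$, with independent signs, has the form
\[
\tfrac12\big(\pm J(vv^*)\pm J(uv^*)\pm J(vu^*)\big).
\]
The three summands are orthogonal, since $[\n_u,\cdot\,]$ multiplies them by $0$, $1$ and $-1$. The four vectors thus have the same norm, which means that $\cD(Y,Y)=0$. It is therefore enough to prove (\ref{sturm}) for $\rho_0$.

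Choose an orthonormal basis $e_0=u,e_1,\dots,e_{n-1}$ with $\rho_0=\sum_ap_aP_a$, and put $t:=\sum_{a\ge1}p_a$. We have $\cD(P_a,P_b)=\langle\Psi,O_{ab}\Psi\rangle$, where $O_{aa}=[\n_a,[\n_a,\cdot\,]]$ and, for $a\ne b$,
\[
O_{ab}\Psi=\tfrac12(\n_a-\n_b)^2\Psi+\tfrac12\Psi(\n_a-\n_b)^2-c_a^*c_b\Psi c_b^*c_a-c_b^*c_a\Psi c_a^*c_b.
\]
We must show that, on the kernel of $[\n_0,\cdot\,]$,
\begin{equation}\label{blocks}
\sum_{a,b\ge1}p_ap_bO_{ab}\le2t\sum_{a\ge1}p_aO_{0a}.
\end{equation}

\emph{Freezing the charges.} Fix a joint eigenspace of the commutators $[\n_a,\cdot\,]$. Let $S_+$ and $S_-$ be the sets of indices with eigenvalue $1$ and $-1$, and call the other indices neutral. By assumption, $0$ is neutral. Writing $e_S$ for the wedge product of the $e_a$, $a\in S$, the eigenspace has the orthonormal basis
\[
(e_S\wedge e_{S_+})(e_S\wedge e_{S_-})^*,
\]
where $S$ runs over the sets of $j-|S_+|$ neutral indices. These vectors do not depend on the ordering of $S$, and permutations of the neutral indices act on them through $S$. The formula for $O_{ab}$ shows that it preserves the eigenspace, and that it acts there as follows:
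\begin{itemize}
\item as $1-\tau_{ab}$ if $a$ and $b$ are both neutral (with $\tau_{aa}=1$);
\item as $\frac12$ if exactly one of them is neutral;
\item as $0$ or $1$ if neither is neutral.
\end{itemize}
Let $s\le t$ be the total weight of the neutral indices $a\ge1$, and let $\sum'$ denote summation over these indices. The left side of (\ref{blocks}) is at most
\[
2\sum\nolimits'_{a<b}p_ap_b(1-\tau_{ab})+s(t-s)+(t-s)^2.
\]
The right side equals $2t\sum'_ap_a(1-\tau_{0a})+t(t-s)$. The constant terms agree, so (\ref{blocks}) follows from (\ref{octopus}).

\emph{General states.} Let $\Psi^0$ be the projection of $\Psi$ onto the kernel of $[\n_u,\cdot\,]$, so that $\|\Psi-\Psi^0\|^2=\cD_\Psi(P_u,P_u)$. If $\rho,\rho'\ge0$ have trace one, then $\Psi\mapsto\cD_\Psi(\rho,\rho')^{1/2}$ is a seminorm bounded by $2\|\Psi\|$. We apply the case just proved to $\Psi^0$, and use the triangle inequality on both sides. This gives the lemma, as $2+2\sqrt2\le5$.
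\end{proof}

\begin{lemma}[Linear growth]\label{lm:growth}
If $k$ is a power of two, then $D_k\le200\,k\,\cE$.
\end{lemma}

\begin{proof}
Let $\rho_x:=\sum_yK^k(x,y)P_y$. By reversibility,
\[
\sum_xw_x\cD_\Psi(P_x,P_x)=2\cE,\quad\sum_xw_x\cD_\Psi(P_x,\rho_x)=2D_k,\quad\sum_xw_x\cD_\Psi(\rho_x,\rho_x)=2D_{2k}.
\]
Lemma \ref{lm:octopus} and Minkowski's inequality give $\sqrt{D_{2k}}\le\sqrt{2D_k}+5\sqrt\cE$. We divide by $\sqrt{2k}$ and iterate, starting from Lemma \ref{lm:first}:
\[
\sqrt{D_k/k}\le\Big(\sqrt3+\frac5{\sqrt2-1}\Big)\sqrt\cE\le\sqrt{200\,\cE}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $\Psi\in\cV_j$ be a unit vector. Choose a power of two $k\in[3/\lambda,6/\lambda)$, so that $(1-\lambda)^k\le e^{-3}<\frac1{20}$. By (\ref{C}), we have $C_k(\Psi)\le C_0(\Psi)/20\le j/20$. The matrix with entries $w_xK^k(x,y)G_{xy}$ is positive semi-definite, so (\ref{W}) and (\ref{spectral}) give
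\[
W_k\le\sum_{x,y}w_xK^k(x,y)\n_x\n_y=\sum_i\kappa_i^k\Big(\sum_xw_xf_i(x)\n_x\Big)^2\le\frac{j^2}n+\frac j{20}.
\]
In the last step, the square with $i=0$ equals $j^2/n$, and all the squares add up to $\sum_xw_x\n_x^2=j$. Since $j\le n/2$, (\ref{D}) now yields $D_k(\Psi)\ge\frac25j$. On the other hand, $D_k(\Psi)\le1200\,\cE(\Psi)/\lambda$ by Lemma \ref{lm:growth}.
\end{proof}

\subsection{Splitting off one magnon}

Because of Theorem \ref{thm:linear}, only boundedly many sectors can compete with the first. To treat them, we use a product rule. The commutator $[\n_x,\cdot\,]$ is a derivation for $\wedge$, and $2$ is not one of its eigenvalues. Hence $Z_x^+\wedge\Phi_x^+=0$ and $(Z\wedge\Phi)_x^+=Z_x^+\wedge\Phi_x^0+Z_x^0\wedge\Phi_x^+$. Summing over $x$, we get
\begin{equation}\label{leibniz}
H_U(Z\wedge\Phi)=(H_UZ)\wedge\Phi+Z\wedge(H_U\Phi)-\sum_x\alpha_xw_x\big(Z_x^+\wedge\Phi_x^-+Z_x^-\wedge\Phi_x^+\big).
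\end{equation}
For $\Psi\in\cM_j$ with $j\ge2$, define
\[
\sigma(\Psi):=\max_{\|Z\|=1}\|\partial_Z\Psi\|,\qquad
\beta(\Psi):=\max_{x,v}\ \max\big\{\|c_v\,\partial_x\Psi\|,\ \|(\partial_x\Psi)\,c_v^*\|\big\},
\]
where $v$ runs over the unit vectors orthogonal to $u_x$. The first is the largest amplitude for removing one magnon. The second controls the interaction of that magnon with the others.

\begin{lemma}[Structure of a counterexample]\label{lm:split}
Suppose that $E_j(U)\le E_1(U)$ for some $j\ge2$, and take the smallest such $j$. Then $j\le3000\gamma$, and every eigenvector $\Psi\in\cV_j$ of $H_U$ with eigenvalue $E_j(U)$ satisfies
\[
\beta(\Psi)\ge\frac{\sigma(\Psi)}{2\gamma}>0.
\]
\end{lemma}

\begin{proof}
The bound on $j$ follows from (\ref{general}), and $\sigma:=\sigma(\Psi)$ is positive by (\ref{parseval}). Choose unit vectors $Z\in\cM_1$ and $\Phi\in\cM_{j-1}$ with $\langle\Psi,Z\wedge\Phi\rangle=\sigma$. Maximality implies that, for all $Z'$ and $\Phi'$,
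\begin{equation}\label{singular}
\langle\Psi,Z'\wedge\Phi\rangle=\sigma\langle Z,Z'\rangle,\qquad\langle\Psi,Z\wedge\Phi'\rangle=\sigma\langle\Phi,\Phi'\rangle.
\end{equation}
Taking $Z'=I$ shows that $Z\in\cV_1$. The second identity says that $\sigma\Phi=\partial_Z\Psi\in\cV_{j-1}$. By the minimality of $j$,
\[
F:=\cE_U(Z)+\cE_U(\Phi)\ge2E_1(U)>0.
\]

Fix $x$. We can write $Z_x^-=\|Z_x^-\|\,vu_x^*$ with a unit vector $v\perp u_x$. Since $\Phi_x^-$ has adjoint-side factor $\n_x$ and $\Phi_x^+=\n_x\Phi_x^+$, the two error terms in (\ref{leibniz}) can be estimated in the same way. For the second,
\[
|\langle\Psi,Z_x^-\wedge\Phi_x^+\rangle|=\|Z_x^-\|\,|\langle\n_xc_v\Psi c_x^*,\Phi_x^+\rangle|\le\beta(\Psi)\|Z_x^-\|\|\Phi_x^+\|,
\]
because $\|\n_xc_v\Psi c_x^*\|=\|c_v\,\partial_x\Psi\|$. For the first, we write $Z_x^+=\|Z_x^+\|\,u_xv^*$ with another such $v$, and use $\Phi_x^-=\Phi_x^-\n_x$. This gives $|\langle\Psi,Z_x^+\wedge\Phi_x^-\rangle|\le\beta(\Psi)\|Z_x^+\|\|\Phi_x^-\|$. Furthermore, by (\ref{H}),
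\[
\sum_x\alpha_xw_x\big(\|Z_x^+\|\|\Phi_x^-\|+\|Z_x^-\|\|\Phi_x^+\|\big)\le\alpha_{\max}\big(\cE(Z)+\cE(\Phi)\big)\le\gamma F.
\]
We take the inner product of (\ref{leibniz}) with $\Psi$ and use (\ref{singular}), to find
\[
\sigma E_j(U)\ge\big(\sigma-\gamma\beta(\Psi)\big)F.
\]
Since $E_j(U)\le E_1(U)\le F/2$, the claim follows.
\end{proof}

It remains to show that $\beta$ is much smaller than $\sigma$ in a large system. For a periodic band, this comes from translation invariance.

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Constants may depend on the band and on $U$, but not on $L$. We begin with two facts about the walk.

Let $\mathbb G_L$ be the Cartesian product of the nearest-neighbour torus with the complete graph on $\{1,\dots,q\}$. For large $L$, connectivity and periodicity imply that $w_{\min}$ is bounded below. They also allow us to replace each edge of $\mathbb G_L$, in a translation-invariant way, by a path of bounded length whose conductances $|P_L(x,y)|^2$ are bounded below. By Cauchy--Schwarz, the Dirichlet form of the walk dominates a constant multiple of that of $\mathbb G_L$. The min-max principle and the bound $\kappa_i^k\le e^{-k(1-\kappa_i)}$ then give
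\begin{equation}\label{torus}
\lambda\ge cL^{-2},\qquad\tr K^k\le C\big(1+L/\sqrt k\big)^d\quad(k\ge1).
\end{equation}
Next, $\sum_y|P_L(x,y)|^2=P_L(x,x)$ converges to $P_\infty(x,x)=\sum_y|P_\infty(x,y)|^2$. The jump lengths of the walk are therefore tight. Testing with the function $x\mapsto e^{2\pi ix_1/L}$ shows that $\lambda\to0$.

Suppose that the theorem fails for arbitrarily large $L$, and take $j$ and a unit vector $\Psi$ as in Lemma \ref{lm:split}. The translations commute with one another and with $H_U$, and they preserve $\cV_j$. We may thus choose $\Psi$ to be an eigenvector of all of them. Then $\|\partial_x\Psi\|$ is constant on translation orbits. Since $\sum_xw_x\|\partial_x\Psi\|^2\le j$, we get
\[
\beta(\Psi)^2\le\max_x\|\partial_x\Psi\|^2\le\frac j{w_{\min}L^d}.
\]

Let $k$ be the largest power of two not exceeding $1/(400\gamma\lambda)$. Then $k\to\infty$, so by (\ref{torus}),
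\[
h:=\frac{\tr K^k}{w_{\min}L^d}\longrightarrow0.
\]
We have $\cE(\Psi)\le E_1(U)/\alpha_{\min}\le\gamma\lambda$, so Lemma \ref{lm:growth} gives $D_k(\Psi)\le\frac12$. The matrix $K^k(x,y)/w_y$ is positive semi-definite by (\ref{spectral}), and its diagonal entries are at most $h$ by periodicity. All its entries are thus at most $h$, and $W_k\le h\sum_{x,y}w_xw_yW_{xy}=hj(j-1)$. From (\ref{C}) and (\ref{D}) we conclude that, for large $L$,
\[
\sigma(\Psi)^2\tr K^k\ge C_k(\Psi)\ge j-\tfrac12-hj^2\ge1.
\]
Hence $\beta(\Psi)^2\le jh\,\sigma(\Psi)^2$. As $j$ is bounded and $h\to0$, this contradicts Lemma \ref{lm:split}.
\end{proof}

\subsection{Arbitrary bands}

Without symmetry, several magnons might gather in a small region, and we must exclude this by a dynamical argument. By (\ref{H}),
\[
H\Psi=\frac14\sum_xw_x\big(\Psi-(1-2\n_x)\Psi(1-2\n_x)\big).
\]
Let $(g_t)_{t\ge0}$ be the random walk on the unitary group of $\h$ that starts at $I$ and is multiplied by the reflection $I-2P_x$ at rate $w_x/4$. Let $\hat g_t$ be its action on $\Lambda\h$. Then, on every $\cM_j$,
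\begin{equation}\label{walk}
e^{-tH}\Psi=\E[\hat g_t\Psi\hat g_t^*]=\E[\hat g_t^*\Psi\hat g_t],
\end{equation}
where the second equality holds because $H$ is self-adjoint. In particular, $e^{-tH}$ preserves positivity and the trace. The next lemma is a matrix version of Liggett's comparison between exclusion and independent walks \cite[Chapter VIII]{Liggett}.

\begin{lemma}[Negative correlation]\label{lm:liggett}
Let $M_0\in\cM_1$ be Hermitian, and let $M_t:=e^{-tH}M_0$. Then $e^{-tH}(M_0\wedge M_0)\le M_t\wedge M_t$ as operators on $\Lambda^2\h$.
\end{lemma}

\begin{proof}
If $M$ is Hermitian, then $M_x^+=u_xv^*$ and $M_x^-=vu_x^*$ for some $v\perp u_x$. Consequently,
\[
M_x^+\wedge M_x^-=M_x^-\wedge M_x^+=-(u_x\wedge v)(u_x\wedge v)^*\le0.
\]
By (\ref{leibniz}), we obtain $(\frac{d}{ds}+H)(M_s\wedge M_s)\ge0$. Thus $s\mapsto e^{-(t-s)H}(M_s\wedge M_s)$ is non-decreasing on $[0,t]$.
\end{proof}

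We will compare both $\beta$ and $\sigma$ with a third quantity, $\nu(\Psi):=\max_{\|e\|=1}\|c_e\Psi\|$.

\begin{lemma}[Contacts are rare]\label{lm:contact}
For every $j\ge2$ and $\delta>0$, there is an integer $n_1(j,\delta)$ with the following property. If $n\ge n_1(j,\delta)$ and $\Psi\in\cM_j$ satisfies $H\Psi=\mu\Psi$ with $\mu\le\lambda$, then
\[
\|c_vc_u\Psi c_u^*\|\le\delta\,\nu(\Psi)\qquad\text{for all orthonormal }u,v\in\h.
\]
\end{lemma}

\begin{proof}
Fix an integer $N\ge2$ and assume that $n\ge\exp(18N8^N)$. Write $\nu=\nu(\Psi)$. The matrix $M_t:=e^{-tH}(P_u+P_v)$ is non-negative and has trace $2$.

\emph{Choice of a time.} Put $X_t:=e^{\lambda t}(M_t-\frac2nI)$, so that $\|X_0\|^2\le2$. By (\ref{one}), the coordinates of $X_t$ in an eigenbasis of $H$ on $\cV_1$ are constants times non-increasing exponentials. Hence
\[
\|X_s-X_t\|^2\le\|X_s\|^2-\|X_t\|^2\qquad(s\le t).
\]
We apply this to the consecutive times $8^iN/\lambda$, $0\le i\le N$. The right sides add up to at most $2$, so there are two consecutive times $s$ and $t=8s$ with $\|X_s-X_t\|^2\le2/N$. Set
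\[
\theta:=e^{-\lambda s}\le e^{-N},\qquad\eps:=e^{-\lambda t}=\theta^8,\qquad r:=\lceil\theta^{-3}\rceil.
\]
Our assumption on $n$ ensures that $n^{-1/2}\le\theta\eps$ and $r\le n$.

Let $m_1\ge\dots\ge m_n\ge0$ be the eigenvalues of $M_t$, with orthonormal eigenvectors $e_1,\dots,e_n$. We claim that
\begin{equation}\label{tail}
\Big(\sum_am_a^2\Big)^{1/2}\le2\eps,\qquad\Big(\sum_{a>r}m_a^2\Big)^{1/2}\le\eta\eps,\qquad\text{where }\eta:=\sqrt{2/N}+4e^{-N/2}.
\end{equation}
The first bound holds because $\|M_t\|\le\sqrt2\,\eps+2n^{-1/2}$. For the second, note that
\[
\|M_t-\theta^7M_s\|=\big\|\eps(X_t-X_s)+(1-\theta^7)\tfrac2nI\big\|\le\big(\sqrt{2/N}+2\theta\big)\eps.
\]
Apart from its $r$ largest eigenvalues, $M_s$ has eigenvalues at most $2/r$, with sum at most $2$. It is therefore within distance $2/\sqrt r\le2\theta^{3/2}$ of a matrix of rank at most $r$. So $M_t$ is within distance $(\sqrt{2/N}+2\theta+2\sqrt\theta)\eps\le\eta\eps$ of such a matrix. The Eckart--Young theorem now gives the second bound.

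\emph{Transport of the two orbitals.} For $\xi\in\Lambda^2\h$, let $c_\xi$ be the adjoint of $\zeta\mapsto\xi\wedge\zeta$. Consider the random unit vectors $\tilde u:=g_tu$ and $\xi:=g_tu\wedge g_tv$. By (\ref{walk}), and since $e^{-\mu t}\ge\eps$,
\begin{equation}\label{transport}
\eps\,\|c_vc_u\Psi c_u^*\|\le\E\|c_\xi\Psi c_{\tilde u}^*\|.
\end{equation}
We have $(u\wedge v)(u\wedge v)^*=\frac12M_0\wedge M_0$. Thus (\ref{walk}) and Lemma \ref{lm:liggett} give
\begin{equation}\label{moments}
\E[\tilde u\tilde u^*]\le M_t\le2\eps I,\qquad\E[\xi\xi^*]\le\sum_{a<b}m_am_b\,(e_a\wedge e_b)(e_a\wedge e_b)^*.
\end{equation}
The numbers $y_{ab}:=\|c_bc_a\Psi\|^2$ form a symmetric matrix with non-negative entries and row sums $(j-1)\|c_a\Psi\|^2\le j\nu^2$. Its operator norm is therefore at most $j\nu^2$.

We split $\xi=\xi'+\xi''$, where $\xi'$ is the projection of $\xi$ onto the span of the $e_a\wedge e_b$ with $a<b\le r$. By (\ref{moments}) and (\ref{tail}),
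\begin{equation}\label{far}
\E\|c_{\xi''}\Psi c_{\tilde u}^*\|^2\le\E\|c_{\xi''}\Psi\|^2\le\sum_a\sum_{b>r}m_am_by_{ab}\le2j\eta\,\eps^2\nu^2.
\end{equation}
For the other part, Cauchy--Schwarz gives
\[
\|c_{\xi'}\Psi c_{\tilde u}^*\|\le\|\xi'\|\,\Gamma,\qquad\text{where }\Gamma^2:=\sum_{a<b\le r}\|c_bc_a\Psi c_{\tilde u}^*\|^2.
\]
Using (\ref{moments}), (\ref{tail}) and (\ref{number}), we find
\[
\E\|\xi'\|^2\le\frac12\Big(\sum_{a\le r}m_a\Big)^2\le2r\eps^2,\qquad\E\,\Gamma^2\le2\eps j\sum_{a<b\le r}y_{ab}\le rj^2\eps\nu^2.
\]
Since $r\sqrt\eps\le2\theta$, another application of Cauchy--Schwarz yields
\begin{equation}\label{near}
\E\|c_{\xi'}\Psi c_{\tilde u}^*\|\le\sqrt2\,jr\eps^{3/2}\nu\le3j\theta\,\eps\nu.
\end{equation}
Inserting (\ref{far}) and (\ref{near}) into (\ref{transport}), we arrive at
\[
\|c_vc_u\Psi c_u^*\|\le\big(\sqrt{2j\eta}+3je^{-N}\big)\nu.
\]
The prefactor depends only on $j$ and $N$, and it tends to $0$ as $N\to\infty$.
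\end{proof}

\begin{lemma}[From electrons to magnons]\label{lm:pair}
Let $j\ge2$, and let $\Psi\in\cV_j$ satisfy $H\Psi=\mu\Psi$ with $\mu\le\lambda$. Then $\nu(\Psi)\le2j^{3/2}\sigma(\Psi)$.
\end{lemma}

\begin{proof}
Normalize $\|\Psi\|=1$. By (\ref{C}) and (\ref{parseval}), we have $j-\mu=C_0(\Psi)\le(1-\lambda)j^2$. As $\mu\le\lambda\le1$, this implies
\[
1-\mu\ge1-\lambda\ge\frac{j-1}{j^2}\ge\frac1{2j}.
\]
Let $e$ be a unit vector and $\Xi:=c_e\Psi$. From (\ref{H}) and the relation $c_e\n_x=\n_xc_e+\langle e,u_x\rangle c_x$, we get
\[
(j-\mu)\Xi=\sum_xw_x\n_x\Xi\n_x+\sum_xw_x\langle e,u_x\rangle(\partial_x\Psi)c_x.
\]
We take the inner product with $\Xi$. The first sum contributes at most $\sum_xw_x\|\n_x\Xi\|^2=(j-1)\|\Xi\|^2$. The second contributes at most
\[
\sigma(\Psi)\sum_xw_x|\langle e,u_x\rangle|\,\|\Xi c_x^*\|\le\sigma(\Psi)\sqrt j\,\|\Xi\|,
\]
by Cauchy--Schwarz and (\ref{number}). Thus $(1-\mu)\|\Xi\|\le\sqrt j\,\sigma(\Psi)$, which proves the lemma.
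\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $n_0:=\max_{2\le j\le3000}n_1\big(j,\frac16j^{-3/2}\big)$. Suppose that $n\ge n_0$ and that $E_j\le\lambda$ for some $j\ge2$. Take $j$ and $\Psi$ as in Lemma \ref{lm:split}, with $\gamma=1$, so that $j\le3000$ and $\beta(\Psi)\ge\sigma(\Psi)/2>0$. Since taking adjoints commutes with $H$ and preserves $\cV_j$, we may choose $\Psi$ Hermitian. The two norms in the definition of $\beta(\Psi)$ are then equal, and Lemmas \ref{lm:contact} and \ref{lm:pair} give
\[
\beta(\Psi)\le\tfrac16j^{-3/2}\nu(\Psi)\le\tfrac13\sigma(\Psi).
\]
This is a contradiction. Hence $E_j>\lambda=E_1$ for all $2\le j\le n/2$.
\end{proof}

\subsection{The three applications}

\begin{proof}[Proof of Corollary \ref{co:full}]
The upper bound in (\ref{full}) follows from the min-max principle, since $H_U$ is a compression of $\widehat H$. For the lower bound, write the annihilation operator of an up electron at the site $x$ as $\hat c_{x\up}=a_{x\up}+b_{x\up}$, according to $\delta_x=P\delta_x+(I-P)\delta_x$. Do the same for down electrons. Then $N':=\sum_x(b_{x\up}^*b_{x\up}+b_{x\dn}^*b_{x\dn})$ counts the electrons outside the band, and the kinetic energy is at least $\Delta N'$. We have
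\[
\hat c_{x\dn}\hat c_{x\up}=a_{x\dn}a_{x\up}+Y_x,\qquad Y_x:=\hat c_{x\dn}b_{x\up}-a_{x\up}b_{x\dn},\qquad\sum_xY_x^*Y_x\le2N'.
\]
We apply the inequality $\|\phi+\psi\|^2\ge(1-\eta)\|\phi\|^2-(\eta^{-1}-1)\|\psi\|^2$ with $\eta:=4U/(\Delta+4U)$, and obtain
\[
\widehat H\ge\frac\Delta{\Delta+4U}\,U\sum_x(a_{x\dn}a_{x\up})^*(a_{x\dn}a_{x\up})+\frac\Delta2N'.
\]
The right side commutes with $N'$. It equals $\frac\Delta{\Delta+4U}H_U$ when $N'=0$, and it is at least $\Delta/2$ when $N'\ge1$. As $\gap(H_U)\le\alpha_{\max}\lambda\le U$, the left side of (\ref{full}) is smaller than $\Delta/2$. The lower bound then follows from the min-max principle.

For the last assertion, $\gap(H_U)\asymp\lambda$ by (\ref{general}), and $\lambda\ge cL^{-2}$ by (\ref{torus}). Under exponential decay, the test function $e^{2\pi ix_1/L}$ gives $\lambda\le CL^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:sc}]
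Identify $\Lambda^p\h\otimes\Lambda^p\overline\h$ with $\cM_p$ through $\xi\otimes\overline\eta\mapsto\xi\eta^*$. The attractive Hamiltonian becomes $\Psi\mapsto-\sum_xw_x\n_x\Psi\n_x$, which is $H-p$ by (\ref{H}). In the repulsive model, $\cM_p$ is the sector with $p$ down spins. It contains exactly one state from each multiplet with $j\le\min(p,n-p)$ magnons, so the claim follows from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:qh}]
The lowest Landau level is the $n$-dimensional irreducible representation of $SU(2)$. Let $(u_x)_{x\in\mathbb S^2}$ be its coherent states, and let $dx$ be the uniform probability measure on the sphere. By Schur's lemma, $n\int P_x\,dx=I$, and $(2n-1)\int P_x\otimes P_x\,dx$ is the projection onto relative angular momentum zero. The contact Hamiltonian is therefore $\frac{2n-1}nH$, where $H$ is built from the weights $n\,dx$ as in Remark \ref{frames}. The kernel of the walk is
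\[
n|\langle u_x,u_y\rangle|^2=n\Big(\frac{1+x\cdot y}2\Big)^{n-1}.
\]
By the Funk--Hecke formula, its non-zero eigenvalues are $\prod_{i=1}^\ell\frac{n-i}{n+i}$ for $0\le\ell\le n-1$. Hence $E_1=\frac2{n+1}$, and Theorem \ref{thm:main} completes the proof.
\end{proof}

\end{document}
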